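# Discrete constant mean curvature tori exist and approximate all smooth ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that immersed discrete constant mean curvature (CMC) tori exist in the integrable theory of Bobenko and Pinkall, and that every smooth CMC torus in $\mathbb R^3$ is a locally uniform $C^1$ limit of them. Each Wente torus is a uniform limit of exactly closed nets with the same period lattice. The proof also determines the closure of the set of spectral curves of smooth CMC tori in every genus, as conjectured by Carberry and Schmidt. Finally, we prove discrete versions of the theorems of Hopf and Alexandrov.

## 1. Introduction

Take a decomposition of a connected surface into polygons, any two of which meet in at most one vertex or one edge. A *circular net* is a pair of maps $f:V\to\mathbb R^3$, $n:V\to S^2$ on its vertices such that:

- each face is mapped to a convex polygon inscribed in a circle;
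- for each edge $vw$, reflection in the plane orthogonal to $f_w-f_v$ takes $n_v$ to $n_w$.

The offsets $f+tn$ have parallel edges. If a face $F$ has area $|F|$, its offset has area $(1+2H_Ft+K_Ft^2)|F|$, and this defines the curvatures [BPW]. The net is *CMC* if $H_F=1$ for all $F$. It is *immersed* if, for each vertex $v$, orthogonal projection along $n_v$ is injective on the star of $v$. This condition excludes nets that close by folding back on themselves.

### Previous results

Smooth CMC tori were discovered by Wente [W] and classified by spectral curves in [PS, Hi, Bo]. They exist in every spectral genus $g\ge2$ [EKT, J].

Discrete CMC nets and their Lax pairs are due to Bobenko and Pinkall [BP]. Pedit and Wu [PW] constructed them by loop group factorization, and Haak [Ha] studied their periodicity by dressing. The best closing results I know either close only one direction or give up the curvature condition:

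- Raujouan, Rossman and Suda [RRS] construct annular nets of constant Gaussian curvature.
- Cho, Leschke and Ogata [CLO] construct discrete CMC cylinders.
- Discrete isothermic tori, without the CMC condition, are constructed in [CLO, HS, LPR].

I know of no earlier proof that an immersed discrete CMC torus exists.

In the smooth theory, the nonsingular genus $g$ spectral curves of tori lie in a set $\mathcal S^g$, on which the translational periods vanish. Carberry and Schmidt [CS] conjectured that they are dense in it. This was known for $g=2$ [CS, CKKS]; see [HOS] for the status in October 2026.

### New results

A smooth CMC torus has a spectral curve $\nu^2=\lambda a(\lambda)$, which we normalize to have Sym point $\lambda=1$. We call the torus *nondegenerate* if this curve is nonsingular and solves the closing conditions transversally. Section 2 defines this and $\mathcal S^g$ precisely.

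To compare a net on $\mathbb Z^2$ with a map on $\mathbb C$, we place its vertices on a linear image of a rectangular grid and interpolate bilinearly.

**Theorem A.** *Let $f:\mathbb C/\Gamma\to\mathbb R^3$ be any smooth immersed torus with $H=1$, in conformal curvature line coordinates, with normal $n$.*

*(a) There is a sequence of immersed discrete CMC tori, with mesh size tending to $0$, whose lifts to $\mathbb C$ converge to $f$. Positions, first derivatives and normals converge uniformly on compact sets.*

*(b) If $f$ is nondegenerate, the convergence can be made uniform on $\mathbb C$, with each net periodic under a subgroup of finite index in $\Gamma$.*

*(c) Suppose in addition that $a$ has real coefficients. Then $\Gamma\subset l_x\mathbb Z+il_y\mathbb Z$ for some $l_x,l_y>0$. For all large $M,N$, the approximating net can be chosen $\Gamma$-periodic on the grid $\frac{l_x}M\mathbb Z+i\frac{l_y}N\mathbb Z$, with the same cross-ratio on all faces. The error at the vertices is $O(M^{-2}+N^{-2})$.*

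These nets are discrete isothermic, and they are also CMC in the sense of [BP].

**Theorem B.** *For every $g\geq2$, the set $\mathcal S^g$ is a smooth manifold of dimension $2g-2$, and the spectral curves of nondegenerate CMC tori are dense in it. Every point of $\mathcal S^2$ is nondegenerate.*

Since $\mathcal S^g\ne\emptyset$ by [EKT, J], part (b) applies to infinitely many tori of each spectral genus $g\ge 2$. The Wente tori are those with $g=2$ and real $a$ [CKKS, §6], so part (c) applies to all of them.

For a face $F$ of an immersed circular net, there is a unique sphere $S_F$ through its vertices that is tangent to the normals there (Section 5). Call the net *Delaunay embedded* if, for every $F$, all other vertices lie strictly outside $S_F$. This implies that the polyhedral surface is embedded. It holds, for example, for fine uniform curvature line grids on a round torus of revolution.

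**Theorem C.** *Suppose a closed immersed CMC circular net has genus zero or is Delaunay embedded. Then $f-n$ is constant, so the net is inscribed in a unit sphere and has radial normals.*

**Method.** Smooth and discrete surfaces with the same spectral curve are restrictions of a single map, defined on a space of functions $\varphi$. Its closing conditions are linear in $\varphi$. We meet them by moving both the curve and the step sizes. The key fact is that the translational closing conditions are always transversal (Lemma 2).

## 2. Periods

### 2.1 The period map

Let $\mathcal A^g$ be the set of polynomials
$$a(\lambda)=\prod_{j=1}^g(\lambda-\alpha_j)(1-\bar\alpha_j\lambda),\qquad 0<|\alpha_j|<1.$$
Those with distinct $\alpha_j$ form a manifold $\mathcal H^g$ of real dimension $2g$. Let $\Sigma$ be the compact Riemann surface of $\nu^2=\lambda a(\lambda)$, and let $\sigma$ be the involution $\nu\mapsto-\nu$. Put $\Sigma^+=\{|\lambda|\le1\}$ and choose a point $p$ over $\lambda=1$.

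We work locally in $a$ and make all choices continuously. Fix $r>0$ with $4r^2<\min|\alpha_j|$, and a branch of $\sqrt a$ near $0$. Then $\zeta=\nu/\sqrt a$ is a coordinate on the disc $|\zeta|<2r$ in $\Sigma^+$, with $\zeta^2=\lambda$.

Let $\mathcal B$ be the real Banach space of bounded odd holomorphic functions on $|\zeta|>r/2$. For $\varphi\in\mathcal B$, there is a unique harmonic function $u_\varphi$ on $\Sigma^+\setminus\{|\zeta|\le r/2\}$ such that
$$u_\varphi=0\ \text{ on }\partial\Sigma^+,\qquad u_\varphi-\operatorname{Re}\varphi\ \text{ extends harmonically to }|\zeta|<2r.$$
To construct it, cut off $\operatorname{Re}\varphi$ and solve a Dirichlet problem. By uniqueness it is odd under $\sigma$. Put $\Theta_\varphi=2\partial u_\varphi$, and let
$$T_a(\varphi)=(\lambda\Theta_\varphi/d\lambda)(p)\in\mathbb R$$
be the normal derivative of $u_\varphi$ at $p$.

For $a\in\mathcal H^g$, the group $H_1(\Sigma^+,\{p,\sigma p\};\mathbb Z)$ is free of rank $g+1$, and $\sigma$ acts on it by $-1$. Choose a basis $\mathfrak c_1,\dots,\mathfrak c_{g+1}$ avoiding the branch points and the disc $|\zeta|\le r$. Define the real-linear *period map*
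$$\Pi_a(\varphi)=\Big(\frac1{2\pi}\int_{\mathfrak c_1}*du_\varphi,\ \dots,\ \frac1{2\pi}\int_{\mathfrak c_{g+1}}*du_\varphi,\ T_a(\varphi)\Big)\in\mathbb R^{g+2}.$$

**Lemma 1.** *There are $\mathbb R$-linearly independent differentials $\omega_1,\dots,\omega_{g+2}$, imaginary along $|\lambda|=1$ and of the form*
$$\omega=\frac{w(\lambda)\,d\lambda}{(\lambda-1)^2\nu},\qquad w\text{ a polynomial of degree}\le g+1,\tag{1}$$
*such that*
$$\Pi_a(\varphi)_j=\operatorname{Re}\frac1{2\pi i}\oint_{|\zeta|=r}\varphi\,\omega_j.\tag{2}$$
*They depend smoothly on $a$. If one root $\alpha$ in the unit disc moves with velocity $\dot\alpha$ and $\varphi$ is fixed, then*
$$\dot\Pi_a(\varphi)_j=-\operatorname{Re}\Big(\dot\alpha\operatorname{Res}_\alpha\frac{\Theta_\varphi\,\omega_j}{d\lambda}\Big).\tag{3}$$

These are forms of the classical reciprocity law and of Rauch's variational formula.

*Proof.* For $j\le g+1$, let $v_j$ be the bounded harmonic function with zero boundary values and a unit jump across $\mathfrak c_j$, whose differential continues across $\mathfrak c_j$. Let $v_{g+2}$ be the Poisson kernel at $p$.

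Suppose $u$ vanishes on $\partial\Sigma^+$ and is harmonic outside a disc $\Delta$ that misses the cycles. Suppose also that $u-\operatorname{Re}\psi$ extends harmonically to $\Delta$, where $\psi$ is holomorphic near $\partial\Delta$. By Green's formula, the $j$-th period of $u$ is a fixed nonzero real multiple of
$$\oint_{\partial\Delta}(u*dv_j-v_j*du)=\operatorname{Im}\oint_{\partial\Delta}\psi\cdot2\partial v_j.\tag{4}$$
If $\Delta$ is $\sigma$-invariant and $\psi$ is odd, only the odd part of $\partial v_j$ contributes. A real multiple $\omega_j$ of this odd part therefore satisfies (2). By Schwarz reflection it extends to $\Sigma$, with at most double poles at $p,\sigma p$ and no others. Hence it has the form (1).

If the odd part of $\sum t_jv_j$ is locally constant, then $t_{g+2}=0$, and its jump cycle is a boundary. That cycle is homologous to $\sum t_j\mathfrak c_j$, so all $t_j$ vanish. This proves independence.

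For fixed $\varphi$, the solution of the Dirichlet problem depends smoothly on $a$. Finitely many $\varphi$ determine the coefficients of $\omega_j$ through (2), so $\omega_j$ is smooth in $a$.

Finally, let $\tau=\sqrt{\lambda-\alpha}$ and write $u_\varphi=\operatorname{Re}(c\tau+O(\tau^3))$ near $\alpha$. The derivative $\dot u_\varphi$ at fixed $\lambda$ vanishes on the boundary and extends harmonically over $|\zeta|<2r$. Its only singularity is $\operatorname{Re}(-\dot\alpha c/2\tau)$. Applying (4) at $\alpha$ gives (3). ∎

### 2.2 Transversality

For $z\in\mathbb C$, reflection extends $\Theta_{z/\zeta}$ to $\Sigma$, with imaginary periods. For $a\in\mathcal H^g$ it has the form
$$\Theta_{z/\zeta}=\frac{b_z(\lambda)\,d\lambda}{\lambda\nu}.$$
The polynomial $b_z$ is real-linear in $z$. For $z\neq0$ it has degree $g+1$, and $b_z(0)\ne0$. Put
$$X(a)=\Pi_a(1/\zeta),\qquad Y(a)=\Pi_a(i/\zeta),\qquad P_a=\operatorname{span}(X(a),Y(a)),$$
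$$\mathcal S^g=\{a\in\mathcal H^g: b_1(1)=b_i(1)=0\}=\{a\in\mathcal H^g:P_a\subset\mathbb R^{g+1}\times0\}.$$
This is the set $\mathcal S^g_{\lambda_0}$ of [CS] for $\lambda_0=1$. Other Sym points are obtained by rotating $\lambda$.

For $g\ge2$ the space $P_a$ is a plane. Otherwise some $\Theta_{z/\zeta}\neq0$ would be the differential of an odd meromorphic function of degree $2$. Such a function would vanish at all $2g$ roots of $a$, which is impossible.

A point $a\in\mathcal H^g$ is the spectral curve of a CMC torus exactly when $a\in\mathcal S^g$ and $P_a$ is *rational*, that is, spanned by integer vectors ([CS, §2]; see also Section 3).

We call $a\in\mathcal S^g$ *nondegenerate* if
$$\mathcal H^g\ni a'\longmapsto(X(a'),Y(a'))\bmod P_a\ \in(\mathbb R^{g+2}/P_a)^2\tag{5}$$
is a local diffeomorphism at $a$. Both sides have dimension $2g$.

**Lemma 2.** *Let $a\in\mathcal S^g$.*

*(i) The map $a'\mapsto(T_{a'}(1/\zeta),T_{a'}(i/\zeta))\in\mathbb R^2$ is a submersion at $a$.*

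*(ii) If $\gcd(b_1,b_i)=\lambda-1$, then $a$ is nondegenerate.*

*Proof.* Let $P=\mathbb R^{g+1}\times0$ in case (i), and $P=P_a$ in case (ii). If the claim fails, there are linear forms $\ell_1,\ell_2$ vanishing on $P$, not both zero, such that $\ell_1(\dot X)+\ell_2(\dot Y)=0$ for every variation of $a$. By (2), they correspond to differentials of the form (1), with numerators $w_1,w_2$ not both zero.

The velocities $\dot\alpha_j\in\mathbb C$ are arbitrary. So (3) shows that
$$W=b_1w_1+b_iw_2$$
vanishes at each $\alpha_j$. By reflection it also vanishes at each $1/\bar\alpha_j$.

Since $X,Y\in P$, formula (2) with $\varphi=z/\zeta$ shows that both differentials vanish at $\lambda=0$. By reflection they vanish at $\infty$. Thus $w_k(0)=0$ and $\deg w_k\le g$. Also $b_1(1)=b_i(1)=0$.

Therefore $W$ has degree at most $2g+1$ and at least $2g+2$ roots, namely $0$, $1$ and the roots of $a$. Hence $W=0$.

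In case (i), $w_k=t_kw$ with $t_k$ real and $w\neq0$. Then $b_{t_1+it_2}=0$, a contradiction.

In case (ii), coprimality shows that $b_i/(\lambda-1)$ divides $w_1/\lambda$. The first has degree $g$ and the second has degree at most $g-1$. Hence $w_1=0$, and then $w_2=0$, a contradiction. ∎

### 2.3 Density

The next proof starts from the Whitham identity used in [CS, §4].

**Lemma 3.** *Let $g\geq 2$. A smooth path in $\mathcal S^g$ along which $P_a$ is constant is itself constant.*

*Proof.* Choose a real basis $z_1(t),z_2(t)$ of $\mathbb C$ such that both vectors $\Pi_{a_t}(z_k/\zeta)$ are constant. Write
$$\Theta_{z_k/\zeta}=dq_k=\frac{\beta_k\,d\lambda}{\lambda\nu},$$
with $q_k$ odd near $\lambda=0$.

Since the periods are constant, the derivative $\dot q_k$ at fixed $\lambda$ is single-valued on $\Sigma^+$. It is odd and imaginary on the boundary, so it extends to $\Sigma$. It has at most simple poles at the branch points and no others. Hence $\dot q_k=c_k(\lambda)/\nu$ with $\deg c_k\le g+1$. The period from $\sigma p$ to $p$ and the last coordinate $T$ are constant, so $(\lambda-1)^2$ divides $c_k$.

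At a root $\alpha$ of $a$, the polar part of $\dot q_k$ is that of $-\dot\alpha\,dq_k/d\lambda$. Therefore
$$\dot q_1dq_2-\dot q_2dq_1=\frac{(c_1\beta_2-c_2\beta_1)\,d\lambda}{\lambda^2a}$$
has no pole there. The numerator has degree at most $2g+2$ and is divisible by $(\lambda-1)^3a$, so it is zero.

It follows that near $\lambda=0$, where $1/q_1$ is a coordinate, $q_2$ is a function of $q_1$ that does not depend on $t$. The same then holds for
$$R=dq_2/dq_1,\qquad \tilde R=(dR/dq_1)^2.$$
Both are rational functions of $\lambda$. The value $R(0)=z_2/z_1$ is not real, and $R(\infty)=\overline{R(0)}$, so $R(0)\neq R(\infty)$. Thus $\lambda\mapsto(R,\tilde R)$ parametrizes an algebraic curve that does not depend on $t$.

We claim that this parametrization is birational. By Lüroth's theorem, $\mathbb C(R,\tilde R)=\mathbb C(\varrho)$ for some rational function $\varrho$. The quadratic differential
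$$dq_1^2=\frac{dR^2}{\tilde R}=\frac{\beta_1^2\,d\lambda^2}{\lambda^3a}$$
on the $\lambda$-sphere is a pullback under $\varrho$. It has order $-3$ at $0$ and $\infty$, and order at least $-1$ elsewhere. Pullback with local degree $m$ changes an order $o$ to $m(o+2)-2$. Hence $\varrho$ is unramified at $0$, and the only other possible preimage of $\varrho(0)$ is $\infty$. That is excluded by $R(0)\ne R(\infty)$. So $\deg\varrho=1$.

Consequently $(R_t,\tilde R_t)=(R_0,\tilde R_0)\circ m_t$ for a Möbius map $m_t$, and $dq_{1,t}^2=m_t^*dq_{1,0}^2$. The map $m_t$ preserves $\{0,\infty\}$ and sends $1$ to a zero of $dq_{1,0}^2$. There are only finitely many such maps.

The roots of $a_t$ are the points of $\mathbb C^*$ at which $dq_{1,t}^2$ has odd order. So $a_t$ takes finitely many values and is constant. ∎

**Proof of Theorem B.** By Lemma 2(i), $\mathcal S^g$ is a manifold of dimension $2g-2$. The locally defined map
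$$\mathcal S^g\to\operatorname{Gr}(2,\mathbb R^{g+1}),\qquad a\mapsto P_a,$$
has a target of the same dimension. In any open subset, take a point where its rank is maximal. By the constant rank theorem and Lemma 3, the map is a local diffeomorphism near this point. Together with Lemma 2(i), this makes the differential of (5) injective at all nearby points of $\mathcal S^g$. Rational planes are dense in the Grassmannian, so some of these nondegenerate points are spectral curves of tori.

Finally, [CS, Theorem 3.2] states that the nonconstant function $b_1/b_i$ has degree $1$ only when $g=0$. Hence $\mathcal S^0=\mathcal S^1=\emptyset$, and $\gcd(b_1,b_i)=\lambda-1$ on $\mathcal S^2$. Now apply Lemma 2(ii). ∎

Some tori may have singular spectral curves. The following lemma covers them.

**Lemma 4.** *If $a_0\in\mathcal A^g$ and $T_{a_0}(z/\zeta)=0$ for all $z$, then $a_0$ is a limit of points of $\mathcal S^g$.*

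*Proof.* We first show that $\mathbf T(a)=(T_a(1/\zeta),T_a(i/\zeta))$ is continuous on $\mathcal A^g$. Let $a_k\to a$. Away from the roots of $a$, the double covers are identified for large $k$. Let $u_k$ be the function $u_{z/\zeta}$ for $a_k$, and put $m_k=\max_{|\zeta|=r}|u_k|$. By the maximum principle, $|u_k|\le m_k$ outside the disc $|\zeta|<r$, and $|u_k-\operatorname{Re}(z/\zeta)|\le m_k+|z|/r$ inside it.

If $m_k$ were unbounded, a subsequence of $u_k/m_k$ would converge away from the roots to a nonzero bounded harmonic function with zero boundary values. Its singularities would be removable, which is a contradiction. So $m_k$ is bounded. The same argument now shows that every subsequential limit of $u_k$ is the function $u_{z/\zeta}$ for $a$. By reflection, the derivatives at $p$ converge too.

Next, let $a^\flat\in\mathcal H^{g'}$ have as its roots the roots of $a_0$ of odd multiplicity. It defines the same Riemann surface, so $a^\flat\in\mathcal S^{g'}$. By Lemma 2(i), there are arbitrarily small two-dimensional discs through $a^\flat$ on whose boundary $\mathbf T$ has winding number $\pm1$.

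Moving the roots of $a_0$ accordingly, with their multiplicities, gives such a disc in $\mathcal A^g$. Now add sufficiently small distinct constants to the $g$ roots $\alpha_j$. The new disc lies in $\mathcal H^g$ and has the same winding number, so it contains a zero of $\mathbf T$. ∎

### 2.4 Steps

For $|c|<r/4$, put
$$\psi_c=\operatorname{artanh}(c/\zeta)=c/\zeta+O(|c|^3)\in\mathcal B.$$
These functions will be the steps of the discrete nets. The quotient $\psi_c/c$ is analytic in $c^2$. Below, a bar over $a$ or $\varphi$ conjugates its coefficients.

**Lemma 5.** *Let $a_0\in\mathcal H^g$.*

*(i) Suppose $\bar a_0\ne a_0$. For every small $\eta>0$, the vectors $\frac d{d\varepsilon}\Pi_{a_0}(\psi_\varepsilon)$ with $0<\varepsilon<\eta$ span $\mathbb R^{g+2}$. The same holds with $\psi_{i\varepsilon}$ in place of $\psi_\varepsilon$.*

*(ii) Suppose $\bar a_0=a_0$. There is an integer matrix $J$ such that $\Pi_{\bar a}(\bar\varphi)=J\,\Pi_a(\varphi)$ for all $\varphi$ and all $a$ near $a_0$.*

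*Proof.* (i) A nonzero linear form annihilating these vectors gives a nonzero differential (1). Near $0$ this differential is $k(\lambda)\,d\zeta$, where $k=2w/((\lambda-1)^2\sqrt{a_0})$.

Since $\partial_c\psi_c=\zeta/(\zeta^2-c^2)$, formula (2) gives $\operatorname{Re}k(\varepsilon^2)=0$ in the first case and $\operatorname{Re}\,ik(-\varepsilon^2)=0$ in the second. In both cases the rational function $k^2$ is real on a real interval. Its points of odd order in $\mathbb C$ are the roots of $a_0$, so these are invariant under conjugation. This contradicts $\bar a_0\neq a_0$.

(ii) The map $\lambda\mapsto\bar\lambda$ lifts to an antiholomorphic map $\Sigma_a^+\to\Sigma_{\bar a}^+$ which is $\zeta\mapsto\bar\zeta$ near $0$. It carries $u_\varphi$ to $u_{\bar\varphi}$ and preserves the fibre over $1$. So it changes $T$ by at most a sign, and it acts on homology by a locally constant integer matrix. ∎

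## 3. Smooth and discrete surfaces from one map

The construction in this section follows the loop group method of [PW]. We include the computations to fix the conventions.

For $a\in\mathcal A^g$, a *Killing field* is a matrix
$$\xi(\zeta)=\begin{pmatrix}\zeta A(\lambda)&B(\lambda)\\C(\lambda)&-\zeta A(\lambda)\end{pmatrix},\qquad\lambda=\zeta^2,\qquad \lambda A^2+BC=a,$$
where $A,B,C$ are polynomials with $\deg A\le g-1$ and $\deg B,\deg C\le g$. We require that $\xi$ has no zeros, that $\zeta^{-g}\xi$ is Hermitian on $|\zeta|=1$, and that $B(0)/C(0)>0$.

Choose the branch of $\sqrt a$ with $s_0:=B(0)/\sqrt{a(0)}>0$, and put $\hat\xi=\xi/\sqrt a$ on $|\zeta|<2r$. Then $\hat\xi^2=1$.

Let $e=\operatorname{diag}(i,-i)$. A loop in $SL_2(\mathbb C)$ is *twisted* if replacing $\zeta$ by $-\zeta$ conjugates it by $e$. We use the following theorem.

**$r$-Iwasawa decomposition** [M, BuP]. *Each twisted loop of class $H^1$ on $|\zeta|=r$ is uniquely a product $\Phi\Phi_+$ of twisted loops of the following kinds. The factor $\Phi$ extends holomorphically to $r<|\zeta|<1/r$ and is unitary on $|\zeta|=1$. The factor $\Phi_+$ extends holomorphically to $|\zeta|<r$, with $\Phi_+(0)=\operatorname{diag}(\rho,1/\rho)$ and $\rho>0$. Both factors depend smoothly on the loop.*

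For $\varphi\in\mathcal B$, factor $\exp(\varphi\hat\xi)=\Phi\Phi_+$. Identify $\mathbb R^3$ with the imaginary quaternions $\mathfrak{su}(2)$. With $\zeta=e^{it}$, define at $t=0$
$$n_\xi(\varphi)=\Phi e\Phi^{-1},\qquad f_\xi(\varphi)=\Phi_t\Phi^{-1}+\tfrac12n_\xi(\varphi).$$
Also put $f^*=f-n$ and $s=s_0\rho^2$. All of these are smooth in $(\xi,\varphi)$.

**Lemma 6.** *Let $\varepsilon,\delta$ be small nonzero real numbers. Let $f_1,\dots,f_4$ be the values of $f_\xi$ at*
$$\varphi,\qquad\varphi+\psi_\varepsilon,\qquad\varphi+\psi_\varepsilon+\psi_{i\delta},\qquad\varphi+\psi_{i\delta}.$$
*If they are not collinear, then with the normals $n_\xi$ they form a face of a circular net. This face has $H=1$ and cross-ratio*
$$-\Big(\frac{\varepsilon(1+\delta^2)}{\delta(1-\varepsilon^2)}\Big)^2.\tag{6}$$

*Proof.* Let $c$ be real or imaginary, and use primes for values at $\varphi+\psi_c$. Then
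$$L:=\Phi^{-1}\Phi'=\Phi_+\,\frac{1+c\hat\xi/\zeta}{\sqrt{1-c^2/\zeta^2}}\,(\Phi_+')^{-1}.$$
Put $k=\sqrt{(1-c^2/\zeta^2)(1-c^2\zeta^2)}$. The product $kL$ extends to the unit disc with only a simple pole at $0$, and it is quaternionic on the unit circle. By reflection and twisting,
$$kL=\begin{pmatrix}w&c\beta\zeta^{-1}-\bar c\beta^{-1}\zeta\\ c\beta^{-1}\zeta^{-1}-\bar c\beta\zeta&\bar w\end{pmatrix},\qquad\beta=\sqrt{ss'},$$
for some constant $w$. Up to conventions, this is the Lax matrix of [BP].

At $t=0$ we have $k=1-c^2$ and $k_t=0$. The increments of $f$ and $f^*$ are $\Phi(L_t\pm\frac12[L,e])\Phi'^{-1}$, respectively. With $E_c=-i\left(\begin{smallmatrix}0&c\\\bar c&0\end{smallmatrix}\right)$, this gives
$$f'-f=\frac{2\sqrt{ss'}}{1-c^2}\,\Phi E_c\Phi'^{-1},\qquad f^{*\prime}-f^*=\pm\frac{f'-f}{ss'}.\tag{7}$$
The sign is $+$ for real $c$ and $-$ for imaginary $c$.

Since $E_c$ anticommutes with $e$, we get $n(f'-f)=-(f'-f)n'$. This is the reflection condition.

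Reversing the step shows that $\Phi E_c\Phi'^{-1}=\Phi'E_c\Phi^{-1}$. So the frames cancel in the quaternionic cross-ratio
$$(f_2-f_1)(f_3-f_2)^{-1}(f_3-f_4)(f_4-f_1)^{-1},$$
and $(E_\varepsilon E_{i\delta}^{-1})^2=-\varepsilon^2/\delta^2$ gives (6). The cross-ratio is negative, so the four points lie on a circle in cyclic order.

Summing the second formula of (7) around the face gives
$$\frac{f_1/s_1+f_3/s_3}{1/s_1+1/s_3}=\frac{f_2/s_2+f_4/s_4}{1/s_2+1/s_4}=:o.$$
Thus $o$ is the intersection of the diagonals, and
$$f_3^*-f_1^*=s_2^{-1}(s_1^{-1}+s_3^{-1})(f_2-o)$$
is parallel to $f_4-f_2$. Likewise $f_4^*-f_2^*$ is parallel to $f_3-f_1$. The area of a quadrilateral is half the determinant of its diagonals, so the mixed area of $f$ and $f^*=f-n$ is zero. This says that $H=1$. ∎

Given steps $(\varepsilon_j)_{j\in\mathbb Z}$ and $(\delta_k)_{k\in\mathbb Z}$, define
$$\varphi_{00}=0,\qquad\varphi_{j+1,k}-\varphi_{jk}=\psi_{\varepsilon_j},\qquad\varphi_{j,k+1}-\varphi_{jk}=\psi_{i\delta_k}.\tag{8}$$
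By Lemma 6, $(f_\xi,n_\xi)(\varphi_{jk})$ is a discrete isothermic CMC net, provided no face is collinear. Steps of the form $\varepsilon,\varepsilon',-\varepsilon,-\varepsilon'$ close trivially, by folding. We will use only positive steps.

Letting $c\to0$ in (7) shows that $z=x+iy\mapsto f_\xi(z/\zeta)$ is a conformal immersion with
$$n_x=(1-s^{-2})f_x,\qquad n_y=(1+s^{-2})f_y.$$
It therefore has $H=1$. We use the classical converse for tori.

**Finite type theorem** ([PS, Hi, Bo]; see [BuP] for the loop group form). *After an isometry of $\mathbb R^3$ and a change $z\mapsto cz$, every torus $\mathbb C/\Gamma\to\mathbb R^3$ with $H=1$ is $z\mapsto f_\xi(z/\zeta)$ for some Killing field $\xi$. For $\gamma\in\Gamma$, the eigenvalue $\mu$ of the monodromy is a nowhere zero holomorphic function on $\Sigma\setminus\{0,\infty\}$. It satisfies $\log\mu=\gamma/\zeta+O(\zeta)$ at $0$, $|\mu|=1$ on $|\lambda|=1$, and*
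$$\mu\circ\sigma=1/\mu,\qquad\mu(p)=\pm1,\qquad d\mu(p)=0.$$

In our notation, $u_{\gamma/\zeta}=\log|\mu|$. Hence $T_a(z/\zeta)=0$ for all $z$. If $a\in\mathcal H^g$, then also
$$\Pi_a(\gamma/\zeta)\in\mathbb Z^{g+1}\times0\qquad(\gamma\in\Gamma).\tag{9}$$
The same condition produces a period in any direction of $\mathcal B$.

**Lemma 7.** *Let $a\in\mathcal H^g$, and let $\chi\in\mathcal B$ satisfy $\Pi_a(\chi)\in\mathbb Z^{g+1}\times0$. Then $f_\xi$ and $n_\xi$ are invariant under $\varphi\mapsto\varphi+\chi$.*

*Proof.* Near $|\zeta|=r$, write $u_\chi=\operatorname{Re}(\chi+h)$ with $h$ odd and holomorphic on $|\zeta|<2r$. By the hypothesis, $\mu=\exp(\chi+h)$ continues to a single-valued function on $\Sigma^+\setminus\{|\zeta|\le r/2\}$. It satisfies $\mu\circ\sigma=1/\mu$, $|\mu|=1$ on the boundary, $\mu(p)=\pm1$ and $d\mu(p)=0$. Put
$$U=\frac{\mu+\mu^{-1}}2+\frac{\mu-\mu^{-1}}{2\nu}\,\zeta\xi.$$
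Both scalar coefficients are holomorphic functions of $\lambda$. This holds at the roots of $a$ too, because $\nu$ is a local coordinate there.

On $|\zeta|=1$, the matrix $\zeta\xi/\nu$ is a Hermitian involution, so $U\in SU(2)$. At $\zeta=1$ we have $U=\pm1$ and $U_t=0$. On $|\zeta|=r$ we have $U=\exp((\chi+h)\hat\xi)$. Hence
$$\exp((\varphi+\chi)\hat\xi)=(U\Phi)\,\big(\Phi_+\exp(-h\hat\xi)\big)$$
is the Iwasawa decomposition. The frame changes from $\Phi$ to $U\Phi$, which leaves $f$ and $n$ unchanged. ∎

**Lemma 8.** *A Killing field $\xi_0$ for $a_0\in\mathcal A^g$ extends to a family of Killing fields $\xi(a)$, for $a$ near $a_0$, that is smooth in the coefficients of $a$.*

*Proof.* Regard $-\det$ as a map from the real vector space of matrices of the given shape and Hermitian symmetry. Its target is the space of polynomials $a$ of degree at most $2g$ with $\lambda^{-g}a$ real on the unit circle. Its complexified differential is
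$$(\dot A,\dot B,\dot C)\mapsto2\lambda A\dot A+C\dot B+B\dot C.$$
The polynomials $B,C$ have degree exactly $g$ and do not vanish at $0$. Let $D=\gcd(B,C)$. By a dimension count, the last two terms give all multiples of $D$ of degree at most $2g$. Since $\xi_0$ has no zeros, $\lambda A$ is coprime to $D$, so the first term gives all residues modulo $D$.

Thus $-\det$ is a submersion at $\xi_0$ and has a local section. Conjugating by a diagonal unitary matrix near the identity restores $B(0)/C(0)>0$. ∎

## 4. Proof of Theorem A

Write $f(z)=f_{\xi_0}(z/\zeta)$, with polynomial $a_0$. In Sections 4.1–4.3 we assume that $a_0$ is nondegenerate. Put
$$P=P_{a_0},\qquad\Pi_0(z)=\Pi_{a_0}(z/\zeta)=xX+yY.$$
Then $\Pi_0:\mathbb C\to P$ is an isomorphism, and $\Pi_0(\Gamma)\subset\mathbb Z^{g+1}\times0$ by (9). The implicit function theorem gives:

> $(*)$ For $(\varphi^1,\varphi^2)\in\mathcal B^2$ near $(1/\zeta,i/\zeta)$, there is a unique $a$ near $a_0$ with $\Pi_a(\varphi^1),\Pi_a(\varphi^2)\in P$. It depends smoothly on $(\varphi^1,\varphi^2)$.

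### 4.1 A convergence criterion

For positive steps, put $x_0=y_0=0$, $x_{j+1}=x_j+\varepsilon_j$ and $y_{k+1}=y_k+\delta_k$.

**Lemma 9.** *Consider a sequence of data, each consisting of a polynomial $a$, periodic positive steps, and a real-linear map $\ell:\mathbb C\to\mathcal B$ with $\Pi_a(\ell(\mathbb C))\subset P$. Suppose that along the sequence the largest step tends to $0$, and*
$$a\to a_0,\qquad\ell(z)\to z/\zeta,\qquad\sup_{j,k}\|\varphi_{jk}-\ell(x_j+iy_k)\|\to0.$$
*Define the real-linear map $G$ by $\Pi_a\circ\ell=\Pi_0\circ G$, and place the vertex $(j,k)$ at $z_{jk}=G(x_j+iy_k)$. Then the nets $(f_{\xi(a)},n_{\xi(a)})(\varphi_{jk})$ are eventually immersed CMC nets. Their positions, first derivatives and normals converge to those of $f$, uniformly on $\mathbb C$.*

*Proof.* We have $G\to\mathrm{id}$. Write $z_{jk}=z'+\gamma$, with $\gamma\in\Gamma$ and $z'$ in a fixed compact fundamental domain. Since $\Pi_a(\ell(G^{-1}\gamma))=\Pi_0(\gamma)$, Lemma 7 shows that $\ell(G^{-1}\gamma)$ is a period of $f_{\xi(a)}$ and $n_{\xi(a)}$. Moreover,
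$$\varphi_{jk}-\ell(G^{-1}\gamma)=z'/\zeta+o(1)$$
uniformly in $j,k$.

The map $(\xi,\varphi)\mapsto(f_\xi,n_\xi)(\varphi)$ is smooth, and the points $(\xi_0,z'/\zeta)$ form a compact set. Also $\psi_c/c\to1/\zeta$ as $c\to0$. Hence, uniformly in $j,k$,
$$f_{jk}=f(z_{jk})+o(1),\qquad n_{jk}=n(z_{jk})+o(1),$$
$$\frac{f_{j+1,k}-f_{jk}}{\varepsilon_j}=f_x(z_{jk})+o(1),\qquad\frac{f_{j,k+1}-f_{jk}}{\delta_k}=f_y(z_{jk})+o(1).$$
This gives the convergence of the bilinear interpolants.

The four edges at a vertex have directions close to those of $f_x,f_y,-f_x,-f_y$. So no face is collinear, and Lemma 6 applies. Under projection along $n_{jk}$, the four convex faces map injectively into four sectors that tile the plane. Thus the net is immersed. ∎

### 4.2 Real $a_0$: parts (c) and (b)

Apply $(*)$ to $(\psi_\varepsilon/\varepsilon,\psi_{i\delta}/\delta)$. This gives $a=a_0+O(\varepsilon^2+\delta^2)$, smooth in $(\varepsilon^2,\delta^2)$.

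Let $J$ be the matrix of Lemma 5(ii). Then $JX=X$ and $JY=-Y$, so $JP=P$. We also have $\bar\psi_\varepsilon=\psi_\varepsilon$ and $\bar\psi_{i\delta}=-\psi_{i\delta}$. Thus $\bar a$ solves the same equations as $a$, and uniqueness gives $\bar a=a$.

It follows that $\Pi_a(\psi_\varepsilon)$ and $\Pi_a(\psi_{i\delta})$ lie in the $+1$ and $-1$ eigenspaces of $J|_P$. So
$$\Pi_a(\psi_\varepsilon)=\tilde\varepsilon X,\qquad\Pi_a(\psi_{i\delta})=\tilde\delta Y,$$
where $\tilde\varepsilon=\varepsilon(1+O(\varepsilon^2+\delta^2))$ and $\tilde\delta=\delta(1+O(\varepsilon^2+\delta^2))$. In particular, $(\varepsilon,\delta)\mapsto(\tilde\varepsilon,\tilde\delta)$ is a local diffeomorphism at $0$.

For $\gamma=x+iy\in\Gamma$, the vectors $2xX=(1+J)\Pi_0(\gamma)$ and $2yY=(1-J)\Pi_0(\gamma)$ are integral. Hence $\Gamma\subset l_x\mathbb Z+il_y\mathbb Z$ for some $l_x,l_y>0$.

For large $M,N$, solve $\tilde\varepsilon=l_x/M$ and $\tilde\delta=l_y/N$. Use the constant steps $\varepsilon,\delta$, and put
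$$\ell(x+iy)=x\,\psi_\varepsilon/\varepsilon+y\,\psi_{i\delta}/\delta.$$
Lemma 9 applies, with $z_{jk}=jl_x/M+ikl_y/N$. Since $\Pi_a(\varphi_{jk})=\Pi_0(z_{jk})$, the net is $\Gamma$-periodic by Lemma 7. Its cross-ratio is constant by (6).

On a fundamental domain, both $\varphi_{jk}-z_{jk}/\zeta$ and $\xi(a)-\xi_0$ are $O(\varepsilon^2+\delta^2)$. This gives the error estimate.

### 4.3 Non-real $a_0$: part (b)

Fix a small $\eta>0$. By Lemma 5(i), there are numbers $\varepsilon_1,\dots,\varepsilon_{g+2}$ and $\delta_1,\dots,\delta_{g+2}$ in $(0,\eta)$ at which the maps
$$(\varepsilon_j)\mapsto\sum_j\Pi_a(\psi_{\varepsilon_j}),\qquad(\delta_k)\mapsto\sum_k\Pi_a(\psi_{i\delta_k})\tag{10}$$
are local diffeomorphisms of $\mathbb R^{g+2}$ for $a=a_0$. This remains true for $a$ in a neighbourhood $\mathcal U$ of $a_0$.

To each list append $M^2$ steps of size $1/M$. The totals are
$$\chi^1=\sum_{j=1}^{g+2}\psi_{\varepsilon_j}+M^2\psi_{1/M},\qquad L_1=\sum_{j=1}^{g+2}\varepsilon_j+M,$$
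$$\chi^2=\sum_{k=1}^{g+2}\psi_{i\delta_k}+M^2\psi_{i/M},\qquad L_2=\sum_{k=1}^{g+2}\delta_k+M.$$
As $M\to\infty$, the pair $(\chi^1/L_1,\chi^2/L_2)$ tends to $(1/\zeta,i/\zeta)$. By $(*)$, for some $M>1/\eta$ there is $a\in\mathcal U$, within $\eta$ of $a_0$, such that $\Pi_a(\chi^1)$ and $\Pi_a(\chi^2)$ lie in $P$.

Now keep $a$ and $M$ fixed. The maps (10) are open near the chosen points, and rational points are dense in $P$. So an arbitrarily small change of the first $g+2$ steps in each list makes $\Pi_a(\chi^1)$ and $\Pi_a(\chi^2)$ rational points of $P$. Make this change, and update $\chi^1,\chi^2,L_1,L_2$.

The rational points of $P$ form the $\mathbb Q$-span of $\Pi_0(\Gamma)$. Hence, for some integer $m>0$,
$$m\Pi_a(\chi^1),\ m\Pi_a(\chi^2)\in\Pi_0(\Gamma).\tag{11}$$
Extend both lists of steps periodically. By Lemma 7, the net defined by (8) closes after $m(g+2+M^2)$ steps in each direction.

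Put $\ell(x+iy)=x\chi^1/L_1+y\chi^2/L_2$. The difference $\varphi_{jk}-\ell(x_j+iy_k)$ is periodic in $j$ and $k$, with the period of the steps. Within one period it is bounded by a constant times the sum of the cubes of the steps. That sum is $O(\eta^3+1/M)$.

So Lemma 9 applies as $\eta\to0$. By (11), the periods $G(mL_1)$ and $G(imL_2)$ of the net lie in $\Gamma$. This proves (b).

### 4.4 Arbitrary tori: part (a)

Now let $a_0\in\mathcal A^g$ belong to any CMC torus. By Lemma 4 and Theorem B, it is a limit of nondegenerate points $a_k\in\mathcal S^g$ with rational planes. By Lemmas 7 and 8, the maps $z\mapsto f_{\xi(a_k)}(z/\zeta)$ are nondegenerate smooth CMC tori. They converge to $f$ smoothly on compact sets. Apply (b) to each of them and take a diagonal sequence. ∎

**Remark.** If $H_F=1$, the corresponding face of $2f-n$ has signed area $K_F|F|$, equal to that of $n$. So the parallel nets $(2f-n,n)$ of our tori are doubly periodic and have Gaussian curvature $1$ on every face of nonzero area. They need not be immersed.

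## 5. Proof of Theorem C

### 5.1 Genus zero

We use Cauchy's sign counting argument. Each edge of $f^*=f-n$ is a real multiple $t_e$ of the corresponding edge $e$ of $f$. On a face $F$, the mixed area of $f$ and $f^*$ vanishes. Thus, for every point $x$ in the plane of $F$,
$$\sum_{e\subset F}t_e\,|e|\,d_e(x)=0.\tag{12}$$
Here $d_e(x)$ is the signed distance from $x$ to the line of $e$, positive inside $F$.

Suppose the $t_e$ on $F$ are not all zero. Taking $x$ inside $F$ shows that they change sign.

Suppose they change sign exactly twice, ignoring zeros. Then two vertices split $\partial F$ into an arc with $t_e\ge0$ and an arc with $t_e\le0$. Take two non-parallel lines, each touching $F$ only at one of these vertices, and let $x$ be their intersection. Then $d_e(x)$ is positive on one arc and negative on the other, contradicting (12). So there are at least four sign changes.

Cauchy's lemma states that if a nonempty set of edges of a simple plane graph is signed, then some vertex meeting a signed edge has at most two sign changes. Applied to the dual graph, it shows that all $t_e$ vanish. Hence $f^*$ is constant.

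### 5.2 A discrete Heintze–Karcher inequality

We follow the strategy of the smooth proof of Montiel and Ros [MR]. Power diagrams replace nearest-point projection.

Let $F$ be a face of an immersed circular net. The reflections in the bisector planes of its edges fix the axis of its circumcircle and carry each $(f_v,n_v)$ to the next. So $d_F=\langle n_v,N_F\rangle$ is the same at all vertices of $F$, where $N_F$ is the unit normal of the face. Choose $N_F$ so that $d_F>0$. Since the net is immersed, this orients the surface.

There is a unique point $m_F$ on the axis with $\langle m_F-f_v,n_v\rangle=0$ for one vertex of $F$, and hence for all of them. It is the centre of $S_F$. The power with respect to $S_F$ is $Q_F(x)=|x-m_F|^2-|f_v-m_F|^2$, and it satisfies
$$Q_F(f_v+tn_v)=t^2\qquad\text{for every vertex }v\text{ of }F.\tag{13}$$

Now suppose the net is closed and Delaunay embedded. For $F'\ne F$, the function $Q_{F'}-Q_F$ is affine. It is nonnegative at the vertices of $F$, and zero only at those shared with $F'$. So it is nonnegative on $F$ and vanishes there only on the common vertex or edge. Any point lying in both faces has $Q_F=Q_{F'}$. Hence the surface is embedded, and it bounds a bounded domain $\Omega$.

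**Proposition 10.** *If a closed Delaunay embedded net has outward normals and $H_F>0$ for all $F$, then*
$$3\operatorname{Vol}(\Omega)\le\sum_F\frac{d_F|F|}{H_F}.$$
*Equality implies $K_F=H_F^2$ for all $F$.*

*Proof.* The open convex cells
$$Z_F=\{x:Q_F(x)<Q_{F'}(x)\text{ for all }F'\ne F\}$$
cover $\mathbb R^3$ up to a null set. The cell $Z_F$ meets the surface exactly in the relative interior of $F$. A point of $Z_F$ strictly on the outer side of the plane of $F$ is joined to that interior by a segment which meets the surface only at its end. Such a point lies outside $\Omega$.

Put $h_F=\langle f_v,N_F\rangle$ for $v\in F$. We have shown that $\Omega\cap Z_F$ lies in the convex set
$$C_F=\{x:\langle x,N_F\rangle\le h_F,\ \ Q_F(x)\le Q_{F'}(x)\text{ for all }F'\text{ sharing an edge with }F\}.$$

If $F'$ shares the edge $vw$ with $F$, then by (13) the plane $Q_F=Q_{F'}$ contains the normal lines at $v$ and $w$. Hence, for small $t\ge0$, the section of $C_F$ by the plane $\langle x,N_F\rangle=h_F-td_F$ is the corresponding face of $f-tn$. Its area is
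$$A(t)=(1-2H_Ft+K_Ft^2)|F|.$$
Let $A(t)$ denote the area of the section for larger $t$ as well. By Brunn's theorem, $\sqrt{A(t)}$ is concave as long as the section is nonempty. On that interval it lies below its tangent at $0$:
$$\sqrt{A(t)}\le(1-H_Ft)\sqrt{|F|}.$$
Therefore
$$\operatorname{Vol}(C_F)\le d_F|F|\int_0^{1/H_F}(1-H_Ft)^2\,dt=\frac{d_F|F|}{3H_F}.$$
Summing over $F$ gives the inequality. Equality forces $A(t)=(1-H_Ft)^2|F|$ for small $t$, that is, $K_F=H_F^2$. ∎

### 5.3 The embedded case

Let $H_F=1$ for all $F$. The signed volume enclosed by $f+tn$ is
$$V(t)=\frac13\sum_F(h_F+td_F)(1+2t+K_Ft^2)|F|.$$
Each face moves with normal speed $d_F$, so also $V'(0)=\sum_F d_F|F|$. Comparing the two expressions for $V'(0)$ gives
$$\sum_Fd_F|F|=\sum_Fh_F|F|=3V(0).$$
Thus $V(0)>0$, so the normals point outward, and equality holds in Proposition 10. Hence $K_F=1$ for all $F$.

On each face, both the area of $f^*$ and its mixed area with $f$ now vanish. For small $\tau$, the corresponding convex faces of $f$ and $f+\tau f^*$ therefore have equal areas and attain equality in Minkowski's mixed area inequality. They are translates of one another. So $f^*$ is constant on each face, and hence everywhere. ∎

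## 6. Remaining questions

In Theorem A(a) and (b), the period lattices may grow along the sequence. I do not know whether the lattice can be kept fixed outside case (c). I also do not know whether plain embeddedness suffices in Theorem C, or whether closed immersed discrete CMC surfaces of genus at least two exist.
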